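# Carleson's convergence problem on the circle below the exponent 1/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the Schrödinger equation on the circle converge almost everywhere to their initial data whenever the data lie in $H^s$ with $s>5/16$. The best previous condition, due to Moyua and Vega (2008), was $s>1/3$. We also obtain the sharp $L^p$ maximal estimate, up to $N^\varepsilon$, for $p\ge 16/3$, and we show that the maximal Hausdorff dimension of the divergence set is $2-4s$ for $1/3\le s\le 1/2$. The proof counts triangles in a graph of major-arc differences.

## 1. Introduction

Carleson [C] and Dahlberg and Kenig [DK] proved that $e^{it\partial_x^2}f\to f$ a.e. for all $f\in H^s(\mathbb R)$ exactly when $s\ge1/4$. Sjögren and Torrea [ST] showed that confining the particle by the potential $x^2$ does not change this threshold. Their proof uses an explicit transformation to the free equation. Lee and Rogers [LR] extended this link to all dimensions, where the free problem is now solved up to the endpoint [B2, DGL, DZ].

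The other basic confined system is a particle on a circle or, by reflection, in a box. There a wave returns arbitrarily often in any time interval, and the threshold is unknown.

Write $\mathbb T=\mathbb R/\mathbb Z$ and $e(y)=e^{2\pi iy}$. For an integer $N\ge2$, consider
$$u(x,t)=\sum_{|n|\le N}c_n\,e(nx+n^2t),\qquad \sum|c_n|^2\le1,\qquad u^*(x)=\sup_{t}|u(x,t)|. \tag{1}$$
It is conjectured that
$$|\{u^*>\lambda\}|\le C_\varepsilon N^{1+\varepsilon}\lambda^{-4}. \tag{2}$$
This would give a.e. convergence for $s>1/4$.

### Previous results

* Moyua and Vega [MV] deduced from Bourgain's Strichartz estimate [B1] that $\|u^*\|_6\le C_\varepsilon N^{1/3+\varepsilon}$. Hence convergence holds for $s>1/3$. The condition $s\ge1/4$ is necessary [MV, EL]. These have remained the best bounds; see [CGZ].
* On $\mathbb T^d$ the same method gives convergence for $s>d/(d+2)$ [WZ, CLS]. For every $d\ge2$ this exponent was recently shown to be sharp [CGZ, X].
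* Fu, Ren and Wang [FRW] showed that the factor $N^{1/3}$ cannot be improved if $n^2$ is replaced by a general uniformly convex sequence. An improvement must therefore use more than curvature.
* Barron [Bar] and Baker [Bak] proved (2) for constant coefficients. Demeter [De] proved (2) for general coefficients in a restricted range of $\lambda$, which did not lower the exponent $1/3$.
* Eceizabarrena and Lucà [EL] studied the periodic version of the question of Sjögren and Sjölin [SS] on the size of divergence sets. For $1/3\le s\le1/2$ they showed that the maximal dimension lies between $2-4s$ and $3-6s$. They conjectured that it is $2-4s$.

### New results

Let $I_j=[j/N,(j+1)/N)$ for $0\le j<N$, and put
$$\Phi(\lambda)=N^2\lambda^{-4}+N^6\lambda^{-16}.$$

**Theorem 1.** For $u$ as in (1) and all $\lambda,\varepsilon>0$, the set $\{u^*>\lambda\}$ meets at most $C_\varepsilon N^\varepsilon\Phi(\lambda)$ of the intervals $I_j$. In particular,
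$$|\{u^*>\lambda\}|\le C_\varepsilon N^\varepsilon\Big(\frac N{\lambda^4}+\frac{N^5}{\lambda^{16}}\Big),$$
and (2) holds for all $\lambda\ge N^{1/3}$.

**Theorem 2.** For $p\ge16/3$ we have $\|u^*\|_{L^p(\mathbb T)}\le C_\varepsilon N^{1/2-1/p+\varepsilon}$. The exponent $1/2-1/p$ is sharp.

This was previously known for $p\ge6$. For $f\in L^2(\mathbb T)$ let
$$u_f(x,t)=\lim_{J\to\infty}\sum_{|n|\le J}\hat f(n)e(nx+n^2t), \tag{3}$$
so that $e^{it\partial_x^2}f=u_f(\cdot,-2\pi t)$. Let $\mathcal D(f)$ be the set of $x$ at which the relation $\lim_{t\to0}u_f(x,t)=u_f(x,0)$ is false or undefined.

**Theorem 3.** Let $5/16<s\le1/2$.

(a) For every $f\in H^s(\mathbb T)$ we have $u_f(x,t)\to f(x)$ a.e. as $t\to0$, and $\|\sup_t|u_f|\|_{16/3}\le C_s\|f\|_{H^s}$.

(b) For such $f$, the series (3) converges uniformly in $t$ for all $x$ outside a set of Hausdorff dimension at most $\max(2-4s,\,6-16s)<1$.

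(c) If $s\ge1/3$, then $\sup_{f\in H^s}\dim_H\mathcal D(f)=2-4s$.

Thus the circle is the only standard torus on which the Strichartz exponent $d/(d+2)$ is not the threshold. Part (c) proves the one-dimensional conjecture of Eceizabarrena and Lucà throughout the range in which convergence was previously known. The portion of (c) corresponding to Demeter's range of $\lambda$ could also be derived from [De]. We do not reach the conjectured threshold: convergence for $1/4\le s\le5/16$ remains open.

### Method

Join two large values of $u$ by an edge when their difference lies on a major arc. This is the Halász–Montgomery method, and its graph-theoretic use in this problem is due to Demeter [De]. Positivity forces the graph to contain many triangles. Third moments of this kind also appear in the work of Guth and Maynard [GM] on Dirichlet polynomials.

Each edge carries a rational approximation to a time difference. If the three fractions around a triangle add up to zero, their denominators factor in a way that gives the conjectured count. If they do not, we show that one edge and one further denominator leave few possible times for the third vertex. A large sieve inequality on each time slice then controls its position.

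**Notation.** We write $\|y\|$ for the distance from $y$ to $\mathbb Z$. The notation $X\lesssim Y$ means $X\le CY$ with $C$ absolute, and $X\lessapprox Y$ means $X\le C_\varepsilon N^\varepsilon Y$ for every $\varepsilon>0$. A *dyadic* number is one of $1,2,4,\dots$. The *dyadic size* of $h\ge1$ is the dyadic $B$ with $B/2<h\le B$. We use freely that a positive integer at most $N$ has $\lessapprox1$ divisors.

## 2. Reduction to a grid

It is convenient to work with $U(x,t)=u(x/2,t/2)=\sum c_ne^{\pi i(nx+n^2t)}$. A *grid point* is a point $(x,t)\in[0,1)^2$ with $Nx\in\mathbb Z$ and $N^2t\in\mathbb Z$.

**Proposition 4.** Let $A\ge1$. Let $Z$ be a set of grid points with distinct $x$-coordinates, and suppose that $|U|^2\ge N/A$ on $Z$. Then
$$|Z|\lessapprox A^2+A^8N^{-2}.$$

*Proof of Theorem 1 from Proposition 4.* Take $A=N/\lambda^2$. The proposition shows that the grid points with $|U|\ge\lambda$ have $\lessapprox\Phi(\lambda)$ different $x$-coordinates. This holds for all $\lambda>0$: for $N<\lambda^2\le3N$ use $A=1$, and for $\lambda^2>3N$ there are no such points.

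Let $U_{jk}$ be the sum with coefficients $c_n(n/N)^{j+2k}$. These coefficients again have $\ell^2$ norm at most 1. For $0\le\xi<1/N$ and $0\le\tau<1/N^2$, Taylor expansion gives
$$|U(x+\xi,t+\tau)|\le\sum_{j,k\ge0}\frac{\pi^{j+k}}{j!\,k!}|U_{jk}(x,t)|.$$
If the left side exceeds $\lambda$, then $|U_{jk}(x,t)|>e^{-4\pi}2^{j+k}\lambda$ for some $j,k$. Since $\sum_{j,k}\Phi(e^{-4\pi}2^{j+k}\lambda)\lesssim\Phi(\lambda)$, the theorem follows for $u$ restricted to $[0,1/2)^2$. Four translates of this square cover $\mathbb T^2$, and translation only changes the phases of the $c_n$. ∎

Sections 3–6 prove Proposition 4. Since $|Z|\le N$, we may assume that $A\le N^{3/8}$, that $N$ is large, and that $Z$ is nonempty.

## 3. A graph with many triangles

For $\tau\in\mathbb R$, the vectors $v(h,b)=(h/N,\,N(h\tau-b))$ with $h,b\in\mathbb Z$ form a lattice of covolume 1. Let $H(\tau)/N$ be the length of a shortest nonzero vector. Thus
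$$H(\tau)=\min_{(q,a)\in\mathbb Z^2\setminus\{0\}}\big(q^2+N^4(q\tau-a)^2\big)^{1/2}.$$
Clearly $H\ge1$, and $H\le2N$ by Minkowski's theorem.

Two lattice vectors of length less than 1 must be parallel. So if $H(\tau)<N$, there is a unique minimizer $(q_\tau,a_\tau)$ with $q_\tau\ge1$, and its entries are coprime. In that case put $\rho(\tau)=a_\tau/q_\tau$. Then
$$H(\tau)=q_\tau W_\tau,\qquad W_\tau=\big(1+N^4(\tau-\rho(\tau))^2\big)^{1/2}. \tag{4}$$
The functions $H,q,W$ are even in $\tau$, and $\rho$ is odd.

The next lemma is a standard theta function bound. We include a proof.

**Lemma 5.** Let $K(x,\tau)=N^{-1}\sum_{n\in\mathbb Z}e^{-\pi n^2/N^2}e^{\pi i(nx+n^2\tau)}$. If $(q,a)$ attains the minimum $H=H(\tau)$, then
$$|K(x,\tau)|^2\lesssim\frac1H\exp\Big(-\frac{N^2\|qx\|^2}{H^2}\Big)+\frac1N.$$

*Proof.* Expand the square with indices $n+h$ and $n$, and apply Poisson summation in $n$. This gives
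$$|K(x,\tau)|^2=\frac1{\sqrt2\,N}\sum_{h,b\in\mathbb Z}(-1)^{hb}e^{\pi ihx}e^{-\pi|v(h,b)|^2/2}.$$
Put $\ell=H/N\le2$. The lattice is a union of rows parallel to $v(q,a)$. They lie at distances $|m|/\ell$ from the origin, $m\in\mathbb Z$, and each has spacing $\ell$. The rows with $m\ne0$ contribute $\lesssim\ell^{-1}\sum_{m\ge1}e^{-\pi m^2/(2\ell^2)}\lesssim1$ to the sum.

On the central row $(h,b)=j(q,a)$. With $y=q(x+a)/2$, its contribution is
$$\sum_je(jy)e^{-\pi j^2\ell^2/2}=\frac{\sqrt2}{\ell}\sum_ke^{-2\pi(y-k)^2/\ell^2}\lesssim\frac1\ell e^{-2\pi\|y\|^2/\ell^2}.$$
Since $\|qx\|\le2\|y\|$, the lemma follows. ∎

Set
$$Q=C_0A^2,\qquad \Lambda=\log N,$$
where $C_0\ge1$ is an absolute constant chosen below. As $A\le N^{3/8}$, we may assume $16\Lambda Q\le N$.

Let $z=(x,t)$ and $z'=(x',t')$ be points of $Z$, and let $\tau=t-t'$. Call them *adjacent* if
$$H(\tau)\le Q\quad\text{and}\quad\|q_\tau(x-x')\|\le\Lambda H(\tau)/N. \tag{5}$$
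Put $w(z,z')=H(\tau)^{-1/2}$ for adjacent points, and $w(z,z')=0$ otherwise. Then $w$ is symmetric and $w(z,z)=1$. Lemma 5 gives
$$|K(z-z')|\lesssim w(z,z')+Q^{-1/2}, \tag{6}$$
with a constant independent of $C_0$. For $Y\subset Z$ define the weighted numbers of edges and triangles,
$$S(Y)=\sum_{z_1,z_2\in Y}w(z_1,z_2),\qquad \Theta(Y)=\sum_{z_1,z_2,z_3\in Y}w(z_1,z_2)w(z_2,z_3)w(z_3,z_1).$$

**Lemma 6.** If $C_0$ is large enough, every nonempty $Y\subset Z$ satisfies $\Theta(Y)\gtrsim|Y|A^{-2}S(Y)$.

*Proof.* Let $p:Y\to[0,\infty)$, and choose unimodular $\theta_z$ with $\theta_zU(z)=|U(z)|$. By Cauchy–Schwarz in $n$,
$$\frac NA\Big(\sum_z p(z)\Big)^2\le\sum_{|n|\le N}\Big|\sum_{z=(x,t)}p(z)\theta_ze^{\pi i(nx+n^2t)}\Big|^2\le e^\pi N\sum_{z,z'}p(z)p(z')|K(z-z')|.$$
Insert (6). For large $C_0$ the term $Q^{-1/2}$ can be absorbed into the left side, so
$$\sum_{z,z'}p(z)p(z')w(z,z')\gtrsim\frac1A\Big(\sum_zp(z)\Big)^2. \tag{7}$$
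Taking $p=1$ gives $S(Y)\gtrsim|Y|^2/A$. Now take $p=w(z_1,\cdot)$ in (7), sum over $z_1\in Y$, and use Cauchy–Schwarz:
$$\Theta(Y)\gtrsim\frac1A\sum_{z_1}\Big(\sum_zw(z_1,z)\Big)^2\ge\frac{S(Y)^2}{A|Y|}\gtrsim\frac{|Y|}{A^2}S(Y).\qquad∎$$

It remains to bound $\Theta(Y)/S(Y)$ from above for some large subset $Y$.

## 4. Choice of the subset

Let $X_t=\{x:(x,t)\in Z\}$. Sort the nonempty slices $X_t$ by the dyadic size of $|X_t|$. This yields a set $\mathcal T$ of times whose slices have the same dyadic size, such that $Z'=\{(x,t)\in Z:t\in\mathcal T\}$ satisfies $|Z|\lessapprox|Z'|$. Since $|Z'|\le N$,
$$|\mathcal T|\,|X_t|\le2N\qquad(t\in\mathcal T). \tag{8}$$
For dyadic $B\le2Q$, $z=(x,t)\in Z'$ and $q\ge1$, define
$$\mathcal Q_B(t)=\{q_{t-t'}:\ t'\in\mathcal T,\ H(t-t')\le B\},$$
$$\sigma_B(z,q)=\#\{x'\in X_t:\ \|q(x-x')\|\le2\Lambda B/N\}.$$
Note that $\mathcal Q_B(t)$ is a set, without multiplicities, of at most $|\mathcal T|$ integers in $[1,B]$.

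**Lemma 7.** There is a set $Y\subset Z'$ with $|Y|\ge|Z'|/2$ such that, for all $z=(x,t)\in Y$ and all dyadic $B\le2Q$,
$$\sum_{q\in\mathcal Q_B(t)}\sigma_B(z,q)\lessapprox B. \tag{9}$$

*Proof.* Fix $t$ and $B$. Put $\delta=2\Lambda B/N\le1/4$, $R=\lfloor1/(2\delta)\rfloor$ and $F(h)=\sum_{x\in X_t}e(hx)$. The Fejér kernel $\sum_{|r|<R}(1-|r|/R)e(ry)$ is nonnegative, and it is $\gtrsim1/\delta$ when $\|y\|\le\delta$. Hence
$$\sum_{x\in X_t}\sigma_B((x,t),q)\lesssim\delta\sum_{|r|<R}|F(qr)|^2.$$
Sum over $q\in\mathcal Q_B(t)$. By (8), the terms with $r=0$ give at most $\delta|\mathcal T||X_t|^2\le2\delta N|X_t|$.

In the other terms $0<|qr|<N$, and each integer occurs as $qr$ in $\lessapprox1$ ways. By Parseval's identity on $\mathbb Z/N\mathbb Z$, these terms give $\lessapprox\delta N|X_t|$.

Since $\delta N\lessapprox B$, the function
$$z=(x,t)\mapsto\sum_{B}B^{-1}\sum_{q\in\mathcal Q_B(t)}\sigma_B(z,q)$$
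has mean $\lessapprox1$ on $Z'$. Let $Y$ be the set where it is at most twice its mean. ∎

Fix this $Y$. A *triangle* is an ordered triple of pairwise adjacent points $z_i=(x_i,t_i)$ of $Y$, with repetitions allowed. Call it *exact* if
$$\rho(t_1-t_2)+\rho(t_2-t_3)+\rho(t_3-t_1)=0, \tag{10}$$
and *inexact* otherwise. These properties do not depend on the order of the vertices. Split $\Theta(Y)=\Theta_{\rm ex}+\Theta_{\rm in}$ accordingly.

## 5. Exact triangles

**Lemma 8.** Let $q_1,q_2$ be positive integers, $V_1,V_2\ge1$ and $y_1,y_2\in\mathbb R$. The number of $x\in(N^{-1}\mathbb Z)/\mathbb Z$ with $\|q_i(x-y_i)\|\le q_iV_i/N$ for $i=1,2$ is
$$\lesssim\gcd(q_1,q_2)\min(V_1,V_2)+q_1q_2V_1V_2/N.$$

*Proof.* Such an $x$ is within $V_i/N$ of $y_i+b_i/q_i$ in $\mathbb T$, for some residue $b_i$ modulo $q_i$. So $b_1/q_1-b_2/q_2$ lies in a fixed arc of length at most $4\max(V_1,V_2)/N$.

Let $d=\gcd(q_1,q_2)$. The map $(b_1,b_2)\mapsto b_1/q_1-b_2/q_2$ is $d$-to-one onto the multiples of $d/(q_1q_2)$ in $\mathbb T$. There are therefore at most $d+4q_1q_2\max(V_1,V_2)/N$ possible pairs. Each pair allows at most $3\min(V_1,V_2)$ values of $x$. ∎

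**Lemma 9.** $\Theta_{\rm ex}\lessapprox(1+Q^{3/2}/N)\,S(Y)$.

*Proof.* Let $q_i,W_i,H_i$ be the quantities in (4) for the side opposite $z_i$. At the cost of a factor 3, we count only triangles with $H_3\ge H_1,H_2$. Fix $z_1,z_2$, and hence $q_3$. It suffices to show that
$$\sum_{z_3}(H_1H_2)^{-1/2}\lessapprox1+Q^{3/2}/N, \tag{11}$$
where $z_3$ runs over the points completing such a triangle.

By (10), each $q_i$ divides the least common multiple of the other two. So $m=\operatorname{lcm}(q_1,q_2,q_3)$ is the least common multiple of any two of them, and the integers $r_i=m/q_i$ are pairwise coprime. Writing $m=gr_1r_2r_3$, we get
$$q_1=gr_2r_3,\qquad q_2=gr_1r_3,\qquad q_3=gr_1r_2,\qquad\gcd(q_1,q_2)=gr_3.$$
Also by (10), the three errors $\tau-\rho(\tau)$ add up to zero. Hence
$$W_3\le W_1+W_2\le2\max(W_1,W_2)\le2W_1W_2.$$
The inequality $H_1H_2\le H_3^2$ reads $r_3^2\le r_1r_2W_3^2/(W_1W_2)$. It follows that
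$$r_3^2\le4r_1r_2\frac{\max(W_1,W_2)}{\min(W_1,W_2)}\qquad\text{and}\qquad r_3^2\le2r_1r_2W_3\le2Q. \tag{12}$$

Fix the factorization $q_3=gr_1r_2$ and the dyadic sizes $V_1,V_2$ of $W_1,W_2$. There are $\lessapprox1$ choices. Let $V_+$ and $V_-$ be the larger and the smaller of $V_1,V_2$.

Each value of $r_3$ now determines $q_1$ and $q_2$. The point $z_3$ is determined by $x_3$, because the $x$-coordinates in $Z$ are distinct. By (5) and Lemma 8, the number of $z_3$ with a given $r_3$ is therefore
$$\lessapprox gr_3V_-+q_1q_2V_1V_2/N.$$
Each has weight $(H_1H_2)^{-1/2}\le2(q_1q_2V_1V_2)^{-1/2}$, and $q_iV_i\le2Q$ if any such point exists. So each $r_3$ contributes
$$\lessapprox\Big(\frac{V_-}{r_1r_2V_+}\Big)^{1/2}+\frac QN$$
to (11). By (12), the number of values of $r_3$ is $\lesssim\min\big((r_1r_2V_+/V_-)^{1/2},\,Q^{1/2}\big)$. This proves (11). ∎

## 6. Inexact triangles

**Lemma 10.** Fix $t_1,t_2\in[0,1)$ with $H(t_2-t_1)\le Q$, dyadic numbers $B,B'\le2Q$, and an integer $1\le q\le B$. Consider the times $t_3\in N^{-2}\mathbb Z\cap[0,1)$ for which
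$$H(t_3-t_1)\le B,\qquad q_{t_3-t_1}=q,\qquad H(t_2-t_3)\le B',$$
and for which (10) fails. Their number is $\lessapprox QBB'/N^2$.

*Proof.* Write the three approximations given by $\rho$ as
$$t_2-t_1=\frac{a_0}{q_0}+\eta_0,\qquad t_3-t_1=\frac aq+\eta,\qquad t_2-t_3=\frac{a'}{q'}+\eta'.$$
Fix the divisor $g=\gcd(q,q')$ of $q$ and the dyadic size $D\le B'$ of $q'$. There are $\lessapprox1$ choices, and we consider one for which some $t_3$ exists. Put
$$V_0=Q/q_0,\qquad V=B/q,\qquad V'=2B'/D.$$
These numbers are at least 1. By (4), they bound $N^2|\eta_0|$, $N^2|\eta|$ and $N^2|\eta'|$ respectively.

Consider the rational number
$$\beta=q\Big(\frac aq+\frac{a'}{q'}\Big).$$
Its reduced denominator is $q'/g\le D/g$, and it lies within $q(V+V')/N^2$ of the fixed number $q(t_2-t_1)$. Distinct fractions with denominators at most $D/g$ differ by at least $g^2/D^2$. So the number of possible $\beta$ is
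$$\lesssim1+\frac{D^2q\max(V,V')}{g^2N^2}.$$

The number $\beta$ determines $q'$, which is $g$ times its denominator. It then determines $aq'+a'q=q'\beta$, and hence $a$ modulo $q/g$. As $|a|\le q$, there are at most $3g$ choices of $a$, and each determines $a'$. Finally, $t_3$ lies within $V/N^2$ of $t_1+a/q$ and within $V'/N^2$ of $t_2-a'/q'$. This leaves at most $3\min(V,V')$ choices. Altogether, the number of $t_3$ is
$$\lesssim g\min(V,V')+\frac{D^2qVV'}{gN^2}. \tag{13}$$
The second term equals $2DBB'/(gN^2)$, which is $\lesssim QBB'/N^2$.

For the first term we use the failure of (10), which says that $\beta\ne qa_0/q_0$. Therefore
$$\frac g{Dq_0}\le\Big|\beta-\frac{qa_0}{q_0}\Big|=q|\eta_0-\eta-\eta'|\le\frac{q(V_0+V+V')}{N^2}.$$
Since $(V_0+V+V')\min(V,V')\le3V_0VV'$, we obtain
$$g\min(V,V')\le\frac{3(q_0V_0)(qV)(DV')}{N^2}=\frac{6QBB'}{N^2}.$$
Together with (13), this proves the lemma. ∎

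**Lemma 11.** $\Theta_{\rm in}\lessapprox Q^3N^{-2}\,S(Y)$.

*Proof.* For an inexact triangle let $q=q_{t_3-t_1}$, and let $B$ and $B'$ be the dyadic sizes of $H(t_3-t_1)$ and $H(t_2-t_3)$. Interchanging $z_1$ and $z_3$ preserves $q$, $B$ and the weight of the triangle. At the cost of a factor 2, we may therefore count only triangles with
$$\sigma_B(z_3,q)\le\sigma_B(z_1,q). \tag{14}$$

Fix adjacent $z_1,z_2$, and fix $B,B'$. We have $q\in\mathcal Q_B(t_1)$. For each such $q$, Lemma 10 leaves $\lessapprox QBB'/N^2$ possible times $t_3$.

At each of these times there are at most $\sigma_B(z_1,q)$ admissible third vertices. Indeed, suppose $z_3=(x_3,t_3)$ is one. Every admissible $(x_3',t_3)$ is also adjacent to $z_1$, so (5) gives $\|q(x_3-x_3')\|\le2\Lambda B/N$. Their number is thus at most $\sigma_B(z_3,q)$, and (14) applies.

Using (9), we conclude that
$$\sum_{z_3}w(z_1,z_3)w(z_3,z_2)\lessapprox\frac1{\sqrt{BB'}}\cdot\frac{QBB'}{N^2}\sum_{q\in\mathcal Q_B(t_1)}\sigma_B(z_1,q)\lessapprox\frac{QB\sqrt{BB'}}{N^2}\lesssim\frac{Q^3}{N^2}.$$
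Sum over the $\lessapprox1$ pairs $B,B'$, multiply by $w(z_1,z_2)$, and sum over $z_1,z_2$. ∎

*Proof of Proposition 4.* Since $S(Y)>0$, Lemmas 6, 9 and 11 give
$$\frac{|Y|}{A^2}\lessapprox1+\frac{Q^{3/2}}N+\frac{Q^3}{N^2}\lesssim1+\frac{A^6}{N^2}.$$
As $|Z|\lessapprox|Y|$, the proposition follows, and with it Theorem 1. ∎

## 7. Maximal estimates and convergence

*Proof of Theorem 2.* Let $p=16/3$. We have $u^*\le\sqrt{3N}$. Use the trivial bound $|\{u^*>\lambda\}|\le1$ for $\lambda\le N^{5/16}$, and Theorem 1 for larger $\lambda$. This gives
$$\|u^*\|_p^p\lessapprox N^{5/3}+\int_{N^{5/16}}^{\sqrt{3N}}\big(N\lambda^{p-5}+N^5\lambda^{p-17}\big)\,d\lambda\lesssim N^{5/3}.$$
Hence $\|u^*\|_p\lessapprox N^{5/16}=N^{1/2-1/p}$. Larger $p$ follow by combining this with the $L^\infty$ bound.

For sharpness, take $c_n=(2N+1)^{-1/2}$. Then $|u(x,0)|\gtrsim N^{1/2}$ for $|x|\le1/(10N)$. ∎

*Proof of Theorem 3.* We begin with (b), for which we need to control partial sums. Let $u$ be as in (1) and put $M_j=\sup_{I_j}u^*$. A symmetric partial sum of $u(\cdot,t)$ is its convolution with a Dirichlet kernel, which is $\lesssim\min(N,1/\|y\|)$ in modulus. So for $x\in I_i$, all these partial sums are, at all times,
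$$\lesssim\sum_j\frac{M_j}{1+|i-j|},$$
where $|i-j|$ denotes distance modulo $N$.

The terms with $M_j\le\lambda$ contribute $\lesssim\lambda\log N$. Theorem 1, summed over the levels $2^k\lambda$, gives $\sum_{M_j>\lambda}M_j\lessapprox\lambda\Phi(\lambda)$. By Markov's inequality, the terms with $M_j>\lambda$ contribute more than $\lambda$ for only $\lessapprox\Phi(\lambda)$ indices $i$. Thus, outside $\lessapprox\Phi(\lambda)$ intervals $I_i$, all partial sums are $\lesssim\lambda\log N$, uniformly in $t$.

Now let $f\in H^s$ and $5/16<s'<s$. Put $\alpha(s')=\max(2-4s',6-16s')$. For $N=2^k$, let $f_k$ be the part of $f$ with frequencies $N/2<|n|\le N$, so that $\|f_k\|_2\lesssim N^{-s}\|f\|_{H^s}$. Apply the preceding bound to the normalized $f_k$ with $\lambda=N^{s'}$. We obtain a set $E_k$, consisting of $\lessapprox N^{\alpha(s')}$ intervals of length $1/N$, outside which all partial sums of $u_{f_k}$ are
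$$\lesssim k\,2^{-k(s-s')}\|f\|_{H^s},$$
uniformly in $t$.

These bounds are summable in $k$. So (3) converges uniformly in $t$ whenever $x\notin\limsup E_k$. Covering $\limsup E_k$ by the intervals of the $E_k$ with $k$ large shows that it has dimension at most $\alpha(s')$. Letting $s'\uparrow s$ proves (b).

At a point of uniform convergence, $u_f(x,\cdot)$ is continuous. Also $u_f(x,0)=f(x)$ a.e., since the partial sums converge to $f$ in $L^2$. The exceptional set has dimension less than 1, hence measure zero. This proves the convergence in (a). The maximal estimate follows by applying Theorem 2 to each $f_k$ and summing.

For $s\ge1/3$ we have $6-16s\le2-4s$, so (b) gives the upper bound in (c). The lower bound is [EL, Theorem 1.1]. It states that for $0<\alpha\le1$ and $0\le s<(2-\alpha)/4$, there is an $f\in H^s(\mathbb T)$ with $\limsup_{t\to0}|u_f(x,t)|=\infty$ on a set of dimension $\alpha$. ∎

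The improvement carries over to the cubic equation, for which [CLS] required $s>1/3$.

**Corollary 12.** Let $s>5/16$, and let $v$ be Bourgain's solution of $i\partial_tv+\partial_x^2v=\pm|v|^2v$ on $\mathbb T$ with datum $f\in H^s$. Then $v$ has a representative such that $v(x,t)\to f(x)$ as $t\to0$ for a.e. $x$.

*Proof.* We use the standard transference argument. By Bourgain's local theory ([B1]; see also [ET]), for small $|t|$ the function $e^{-it\partial_x^2}v(t)$ agrees with an element of $H^b(\mathbb R;H^s)$ for some $b>1/2$. Fourier inversion in time and Cauchy–Schwarz give, for these $t$,
$$v(t)=\int e^{it\tau}e^{it\partial_x^2}g_\tau\,d\tau,\qquad\int\|g_\tau\|_{H^s}\,d\tau<\infty.$$
By Theorem 3, the linear flow maps $H^s$ boundedly into $L^2(\mathbb T;C[-1,1])$. The integral therefore converges in this space, and its value at $t=0$ is $f$. ∎
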